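\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathfrak X}
\newcommand{\G}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\im}{\operatorname{im}}
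\newcommand{\rank}{\operatorname{rank}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dv}{\operatorname{\underline{dim}}}

\title{Generic Modules for Arbitrary Quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every quiver and every dimension vector, we give a closed formula for a representation with integer entries whose quiver Grassmannians all have the same dimensions as those of a general representation. The formula produces a brick for each Schur root and the exceptional module for each real Schur root. It extends to a class of zero-relation algebras, and for gentle algebras it gives Carroll's up-and-down modules. As applications we construct, in characteristic zero, optimal dimension expanders and a hitting set of polynomial size for noncommutative rank.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

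Let $Q$ be a quiver and $\beta$ a dimension vector. Kac \cite{Kac} showed that a general representation of dimension $\beta$ is a direct sum of bricks whose dimension vectors depend only on $\beta$. Schofield \cite{Sch} and Derksen--Weyman \cite{DW} found algorithms for these dimension vectors, and Schofield also determined the dimension vectors of the subrepresentations of a general representation. These results say how a general representation behaves, but they do not exhibit one. For real Schur roots there is an inductive construction of suitable matrices \cite{Rin}. For a wild quiver and an arbitrary $\beta$, the usual recourse is to choose the matrices at random.

Carroll \cite{Car} drew attention to this gap and closed it for gentle algebras, in each irreducible component of their representation varieties; see \cite{GLS} for a later account in terms of surfaces. His up-and-down modules place two opposite flags at each vertex and let the arrows match basis vectors along these flags. The construction depends on the fact that two flags have a single generic relative position. With three or more flags there are moduli, and the classification problem is in general wild.

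In this article we remove the bound on the number of flags. At a vertex $x$ we take the polynomials in $z$ of degree less than $\beta_x$. We give the ends of the arrows at $x$ distinct integers, fix a sufficiently large prime $\ell$, and let an arrow $a$ with labels $p$ and $q$ act by
\[
(z-p)^i\longmapsto \ell^{\,i}\,(z-q)^{\beta_{ha}-1-i}
\qquad (0\le i<\min(\beta_{ta},\beta_{ha})),
\]
and by zero on the remaining powers of $z-p$. The same rule makes sense for a class of zero-relation algebras containing all gentle algebras. The main theorem (theorem \ref{thm:main}) is a transversality statement for the resulting module $M$. It has the following consequences.
\begin{itemize}
\item[a.] Every quiver Grassmannian of $M$ has the same dimension as that of a general module. In particular, $M$ is stable for all weights for which a general module is stable (corollary \ref{cor:grass}).
\item[b.] If there is an open orbit, then $M$ lies in it (corollary \ref{cor:open}).
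\item[c.] For an acyclic quiver, applying the formula to the terms of the canonical decomposition gives bricks without mutual extensions. Together with their perturbations modulo a power of $\ell$, they give a dense set of modules (corollary \ref{cor:kac}).
\end{itemize}

Two applications concern generalized Kronecker quivers. Explicit dimension expanders were constructed in \cite{LZ}, \cite{BY} and \cite{FG}, and lossless ones over finite fields in \cite{GRX}. Reineke \cite{Rei} determined the best possible expansion by showing that general matrices attain it. Corollary \ref{cor:expander} attains it with explicit matrices. In section \ref{sec:hom} we obtain polynomially many explicit semi-invariants whose common zeros are the unstable representations. This gives a hitting set of polynomial size for noncommutative rank, as asked for in \cite{GGOW}. For the special case of rational formulas, a hitting set of quasipolynomial size was found in \cite{ACM}.

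The proof adapts the limit linear series method of Eisenbud and Harris \cite{EH1}, \cite{EH2}. Modulo $\ell$, the conditions defining a subrepresentation break into Schubert conditions, and a Wronskian shows that these meet properly. Degenerations of this kind are studied by Brion \cite{Bri}, and Schubert calculus is applied to general quiver representations in \cite{CB2} and \cite{DSW}. Wronskians were introduced into explicit constructions of subspaces by Guruswami and Kopparty \cite{GK}, and are used for expanders in \cite{FG}. They also underlie the parallel algorithm for noncommutative rank in the recent preprint \cite{CGGRT}. We cite that preprint from memory and have not compared the two constructions, so the Kronecker case of section \ref{sec:hom} may overlap with it or with its sequels. The rounding step in that section is due to Ivanyos, Qiao and Subrahmanyam \cite{IQS}.

The canonical decomposition is an input to (c). The module $M$ itself need not split as a general module does, and section \ref{sec:example} gives an example.

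\section{Preliminary Definitions}\label{sec:prelim}

Throughout, $\kk$ is an algebraically closed field of characteristic zero, and $Q$ is a finite quiver without isolated vertices. Loops and oriented cycles are allowed. An arrow $a$ has a tail end at the vertex $ta$ and a head end at the vertex $ha$. The empty set has dimension $-\infty$, so a variety whose dimension is bounded by a negative number is empty.

\begin{definition}
A \emph{system of ports} on $Q$ is a partition $\X$ of the set of all ends of arrows. Each class $\pi$, called a \emph{port}, must lie at one vertex $x(\pi)$ and contain at most one head end and at most one tail end. We write $a^-$ and $a^+$ for the ports containing the tail end and the head end of $a$. The associated algebra is
\[
A=\kk Q/\langle\, ba \mid a^+=b^-\,\rangle .
\]
\end{definition}

If each port contains only one end, then $A=\kk Q$. Every gentle algebra arises from a system with at most two ports at each vertex; these play the role of the colors in \cite{Car}. We put no bound on the number of ports.

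\subsection{Representation Spaces}
Fix spaces $V_x$ of dimension $\beta_x$, and put $V_\pi=V_{x(\pi)}$. Let $\Rep_A(\beta)$ be the variety of $A$-module structures on these spaces, with its usual action of $\GL(\beta)=\prod_x\GL(V_x)$. A \emph{rank map} is a function $r:Q_1\to\mathbb N$ such that
\[
r(a)\le\min(\beta_{ta},\beta_{ha}),\qquad r(a)+r(b)\le\beta_{ha}\ \text{ whenever } a^+=b^-.
\]
Let $\cO(\beta,r)$ be the set of modules $N$ with $\rank N_a=r(a)$ for all $a$. The larger group
\[
\G=\prod_{\pi\in\X}\GL(V_\pi)
\]
acts on $\Rep_A(\beta)$ by $(gN)_a=g_{a^+}N_a\,g_{a^-}^{-1}$. This action preserves the relations, though not the isomorphism classes.

\begin{proposition}[cf.\ \cite{DCS}]\label{prop:orbit}
The nonempty sets $\cO(\beta,r)$ are the $\G$-orbits. In particular, each irreducible component of $\Rep_A(\beta)$ is the closure of one of them.
\end{proposition}
\begin{proof}
For each arrow $a$, choose a basis of a complement to $\ker N_a$ in $V_{a^-}$. Its image is a basis of $\im N_a\subset V_{a^+}$, which lies in the kernel of the arrow leaving $a^+$, if there is one. The vectors chosen in each $V_\pi$ are therefore independent, and can be completed to a basis by vectors in that kernel. In these bases the matrices of $N$ depend only on $r$.
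\end{proof}

We write $\Gr_\gamma(N)$ for the projective variety of submodules of $N$ of dimension vector $\gamma$. For a weight $\theta$, a nonzero module $N$ is \emph{$\theta$-semistable} if $\theta(\dv N)=0$ and $\theta(\dv U)\le0$ for all submodules $U$. It is \emph{$\theta$-stable} if moreover the inequality is strict for $0\ne U\ne N$. Stable modules are bricks, and there are no nonzero maps between nonisomorphic $\theta$-stable modules.

When $A=\kk Q$ we always take $r(a)=\min(\beta_{ta},\beta_{ha})$ and omit $r$ from the notation. In this case the Euler form
\[
\langle\alpha,\beta\rangle=\sum_x\alpha_x\beta_x-\sum_a\alpha_{ta}\beta_{ha}
\]
computes $\dim\Hom-\dim\Ext^1$. For a general $N$ of dimension $\beta$, the variety $\Gr_\gamma(N)$ is empty or has dimension $\langle\gamma,\beta-\gamma\rangle$ \cite[\S3]{Sch}.

We will use the dimension count behind Kleiman's theorem \cite{Kle}.

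\begin{lemma}\label{lem:kleiman}
Let a connected algebraic group $\Gamma$ act transitively on a variety $\widetilde P$. Let $P,Z\subset\widetilde P$ be irreducible subvarieties, and let $c=\codim P$. Suppose that for some $g_0\in\Gamma$ the set $P\cap g_0Z$ is nonempty and of dimension at most $\dim Z-c$. Then for general $g$ the set $P\cap gZ$ is nonempty and of dimension $\dim Z-c$.
\end{lemma}
\begin{proof}
The variety $\{(g,z,p)\in\Gamma\times Z\times P\mid gz=p\}$ is smooth over $Z\times P$ of relative dimension $\dim\Gamma-\dim\widetilde P$. So all its components have dimension $\dim\Gamma+\dim Z-c$. By the theorem on dimensions of fibers, a component meeting the fiber over $g_0$ dominates $\Gamma$. The assertion follows.
\end{proof}

\section{Osculating Flags}\label{sec:flags}

In this section we choose the flags that replace the two opposite flags of the gentle case. Let $\kappa$ be a field and $\kappa[z]_{<d}$ the space of polynomials of degree less than $d$. For $p\in\kappa\cup\{\infty\}$ and $0\le i<d$, put
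\[
e_i^p=(z-p)^i\quad(p\neq\infty),\qquad e_i^\infty=z^{d-1-i}.
\]
The \emph{order at $p$} of a nonzero polynomial is the least $i$ for which $e^p_i$ occurs in it. The subspaces defined by lower bounds on the order form the \emph{osculating flag} at $p$. Let $N_p$ be the unipotent group of this flag. It is generated by the root subgroups $e_i^p\mapsto e_i^p+s\,e_j^p$, for $i<j$, which fix the other basis vectors.

The nonzero elements of an $m$-dimensional subspace have exactly $m$ distinct orders $k_1<\dots<k_m$ at $p$. The subspaces with given orders form one $N_p$-orbit in the Grassmannian, a \emph{Schubert cell at $p$}, of codimension $\sum_ik_i-\binom m2$.

\begin{definition}
A \emph{placement} for $\beta$ consists of a prime $\ell\ge\max_x\beta_x$ and a function $p:\X\to\Z\cup\{\infty\}$ such that distinct ports at the same vertex have distinct images in $\mathbb F_\ell\cup\{\infty\}$.
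\end{definition}

A placement exists as soon as $\ell$ is at least every $\beta_x$ and at least the number of ports at every vertex. From now on we fix one, take $V_x=\kk[z]_{<\beta_x}$, and write $e_i^\pi$ for the element $e_i^{p(\pi)}$ of $V_\pi$. For each $\pi$ these vectors form a $\Z$-basis of $\Z[z]_{<\beta_{x(\pi)}}$.

\subsection{Some Schubert Calculus}
The following is the dimension theorem of Eisenbud and Harris \cite{EH1}. We include the proof, since we need it in characteristic $\ell$.

\begin{lemma}\label{lem:wronski}
Let $\kappa$ be algebraically closed, of characteristic zero or at least $d$. Let $\Omega_1,\dots,\Omega_n$ be Schubert cells in $\Gr(m,\kappa[z]_{<d})$ at distinct points of $\kappa\cup\{\infty\}$. Then
\[
\dim(\Omega_1\cap\dots\cap\Omega_n)\le m(d-m)-\sum_j\codim\Omega_j .
\]
\end{lemma}
\begin{proof}
Let $W(U)$ be the Wronskian of a basis of $U$, defined up to a scalar. Take a monic basis with degrees $n_1<\dots<n_m$. Then $W(U)$ has degree $\sum n_i-\binom m2\le m(d-m)$, with leading coefficient $\prod_{i<j}(n_j-n_i)$. This coefficient is nonzero by the assumption on the characteristic. Since $W(U)$ is linear in the Pl\"ucker coordinates, we obtain a morphism
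\[
W:\Gr(m,\kappa[z]_{<d})\longrightarrow\mathbb P\bigl(\kappa[z]_{<m(d-m)+1}\bigr)
\]
which pulls back $\cO(1)$ to an ample bundle. Hence $W$ is finite.

Suppose that $U$ has orders $k_1<\dots<k_m$ at $p$. Then $W(U)$ has order at least $\sum k_i-\binom m2$ at $p$. For $p\neq\infty$ this follows by expanding the determinant in a basis with these orders, and for $p=\infty$ it follows from the formula for the degree. So $W$ maps the intersection into the space of nonzero polynomials with order at least $\codim\Omega_j$ at the $j$-th point for every $j$. This projective space is empty or has dimension $m(d-m)-\sum_j\codim\Omega_j$.
\end{proof}

\section{Osculating Modules}\label{sec:modules}

Fix a rank map $r$, and let $\Z_{(\ell)}\subset\kk$ be the localization of $\Z$ at $\ell$.

\begin{definition}
The \emph{osculating module} $M(\beta,r)$ has the spaces $V_x$ and the maps
\begin{equation}\label{eq:module}
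M(\beta,r)_a:\ e_i^{a^-}\longmapsto
\begin{cases}\ell^{\,i}\,e^{a^+}_{\beta_{ha}-1-i}&\text{if } i<r(a),\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Let $\cM(\beta,r)$ be the set of all modules $gM(\beta,r)$, where $g\in\G(\Z_{(\ell)})$ is congruent to $1$ modulo $\ell$.
\end{definition}

\begin{proposition}\label{prop:family}
The set $\cM(\beta,r)$ is a Zariski dense subset of $\cO(\beta,r)$. If $A=\kk Q$ and $b=\max_x\beta_x$, then $\cM(\beta)$ contains every integral representation congruent to $M(\beta)$ modulo $\ell^{\,b}$.
\end{proposition}
\begin{proof}
Write $M=M(\beta,r)$. If $a^+=a'^-$, then the image of $M_a$ is spanned by basis vectors of index at least $\beta_{ha}-r(a)\ge r(a')$, and these are killed by $M_{a'}$. So $M\in\cO(\beta,r)$. Density follows from proposition \ref{prop:orbit}, because the congruence subgroup is dense in $\G$.

Now let $A=\kk Q$. If $M_a$ is surjective, it has a right inverse $s$ with $\ell^{\,b-1}s$ integral. For an integral matrix $\Xi$ we then have
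\[
M_a+\ell^{\,b}\Xi=M_a(1+\ell^{\,b}s\,\Xi),
\]
and the last factor is congruent to $1$. If $M_a$ is injective, we use a left inverse. Each port contains only one end, so these factors can be chosen independently.
\end{proof}

\begin{example}
Let $A$ be gentle, and place the ports at each vertex at $0$ and $\infty$. In the bases $1,z,z^2,\dots$, every arrow sends basis vectors to multiples of basis vectors. The graph recording the nonzero entries is the up-and-down graph of \cite{Car}, with $0$ and $\infty$ corresponding to the two signs. Thus $M(\beta,r)$ is an up-and-down module whose band parameters are powers of $\ell$.
\end{example}

\subsection{Main Theorem and Consequences}
For a dimension vector $\gamma\le\beta$, put
\[
X=\prod_{x\in Q_0}\Gr(\gamma_x,V_x),\qquad
\widetilde X=\prod_{\pi\in\X}\Gr(\gamma_{x(\pi)},V_\pi).
\]
The group $\G$ acts transitively on $\widetilde X$. We regard $X$ as the diagonal subvariety of $\widetilde X$, and write $c$ for its codimension. We state the theorem and derive its consequences first; the proof is in section \ref{sec:proof}.

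\begin{theorem}\label{thm:main}
Let $M\in\cM(\beta,r)$, and let $H$ be the identity component of the stabilizer of $M$ in $\G$. For every $\gamma\le\beta$ and every $H$-stable closed subset $Y\subset\widetilde X$,
\[
\dim(X\cap Y)\le\dim Y-c .
\]
\end{theorem}

\begin{corollary}\label{cor:grass}
Let $M\in\cM(\beta,r)$, and let $N\in\cO(\beta,r)$ be general. Then $\dim\Gr_\gamma(M)=\dim\Gr_\gamma(N)$ for all $\gamma$. In particular:
\begin{itemize}
\item[a.] $M$ and $N$ have submodules of the same dimension vectors;
\item[b.] for every $\theta$, the module $M$ is $\theta$-stable, or $\theta$-semistable, exactly when $N$ is;
\item[c.] if $A=\kk Q$, then $\Gr_\gamma(M)$ is empty or has dimension $\langle\gamma,\beta-\gamma\rangle$.
\end{itemize}
\end{corollary}
\begin{proof}
Let
\[
Y=\{(U_\pi)\in\widetilde X\mid M_a(U_{a^-})\subset U_{a^+}\text{ for all }a\}.
\]
Then $\Gr_\gamma(gM)=X\cap gY$ for all $g\in\G$, and each irreducible component $Y_j$ of $Y$ is $H$-stable. If $X\cap Y_j$ is nonempty, the theorem bounds its dimension by $\dim Y_j-c$. By lemma \ref{lem:kleiman}, $X\cap gY_j$ is then nonempty of dimension $\dim Y_j-c$ for general $g$. Hence $\dim\Gr_\gamma(M)\le\dim\Gr_\gamma(N)$. The opposite inequality is the semicontinuity of fiber dimension for a proper map.
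\end{proof}

\begin{corollary}\label{cor:open}
Let $M\in\cM(\beta,r)$, and let $N\in\cO(\beta,r)$ be general. Suppose that $E$ is a module whose $\GL(\alpha)$-orbit is open in $\cO(\alpha,r')$. Then
\[
\dim\Hom(E,M)=\dim\Hom(E,N),\qquad \dim\Hom(M,E)=\dim\Hom(N,E),
\]
and in each equation the general elements of the two spaces have the same rank at every vertex. In particular, if $\cO(\beta,r)$ contains an open $\GL(\beta)$-orbit, then $M$ lies in it.
\end{corollary}
\begin{proof}
Put $h=\dim\Hom(E,M)$, and let $\gamma$ be the rank vector of a general element of this space. Let $P_x$ be the variety of linear maps $E_x\to V_x$ of rank $\gamma_x$, and form the diagonal inclusion
\[
P=\prod_xP_x\ \subset\ \widetilde P=\prod_\pi P_{x(\pi)} .
\]
Let $\G'$ be the analogue of $\G$ for $\alpha$. The group $\G'\times\G$ acts transitively on $\widetilde P$. Define
\[
Z=\{(f_\pi)\in\widetilde P\mid f_{a^+}E_a=M_af_{a^-}\text{ for all }a\}.
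\]
Then $P\cap(g',g)Z$ is the set of homomorphisms $g'E\to gM$ of rank $\gamma$.

Taking images gives maps $P\to X$ and $\widetilde P\to\widetilde X$. Call the dimensions of their fibers $\varphi$ and $\widetilde\varphi$. The codimension of $P$ is $c'=c+\widetilde\varphi-\varphi$. The second map is $\G$-equivariant, and $\G'$ acts transitively on each of its fibers.

Let $Z_j$ be an irreducible component of $Z$. Let $S_m\subset\widetilde X$ be the constructible set over which the fibers of $Z_j$ have dimension $m\geq0$. Its closure is $H$-stable and has dimension at most $\dim Z_j-m$. Consider the pairs $(g',f)\in\G'\times P$ with $f\in g'Z_j$ and $\im f\in S_m$. We count parameters by choosing first $\im f$, then $f$, and then $g'$. By the theorem, these pairs form a set of dimension at most
\[
(\dim Z_j-m-c)+\varphi+(\dim\G'-\widetilde\varphi+m)=\dim\G'+\dim Z_j-c' .
\]
So for general $g'$ we have $\dim(P\cap g'Z_j)\le\dim Z_j-c'$ for all $j$.

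For general $g'$ we also have $g'E\cong E$, because the orbit of $E$ is open. Hence for some $j$ the set $P\cap g'Z_j$ is nonempty of dimension $h$, and $h\le\dim Z_j-c'$. By lemma \ref{lem:kleiman}, for general $N$ the homomorphisms $E\to N$ of rank $\gamma$ form a nonempty set of dimension at least $h$. By semicontinuity, $\dim\Hom(E,N)\le h$. So equality holds, and the maps of rank $\gamma$ are dense in $\Hom(E,N)$.

The proof for $\Hom(M,E)$ is the same, with kernels in place of images. For the last assertion, take $E$ in the open orbit. A general map $E\to N$ is then an isomorphism, and therefore so is a general map $E\to M$.
\end{proof}

We now return to Kac's decomposition. Recall that $\alpha$ is a \emph{Schur root} if a general representation of dimension $\alpha$ is a brick. It is \emph{real} if $\langle\alpha,\alpha\rangle=1$, in which case that brick has no self-extensions and its orbit is open. Otherwise it is \emph{imaginary}, and the brick has self-extensions. We need the following results for an acyclic quiver.
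\begin{itemize}
\item[i.] If $\beta=\alpha_1+\dots+\alpha_s$ is the canonical decomposition, then the $\alpha_i$ are Schur roots. For $i\neq j$ we have $\Ext^1(N_i,N_j)=0$ for a general pair of dimensions $\alpha_i,\alpha_j$ \cite{Kac}.
\item[ii.] If $\alpha$ is a Schur root, a general representation of dimension $\alpha$ is stable for the weight $\theta_\alpha=\langle\alpha,-\rangle-\langle-,\alpha\rangle$ \cite[Theorem 6.1]{Sch}.
\item[iii.] If $N,N'$ are indecomposable and $\Ext^1(N',N)=0$, then every nonzero map $N\to N'$ is injective or surjective \cite[Lemma 4.1]{HR}.
\end{itemize}

\begin{corollary}\label{cor:kac}
Let $A=\kk Q$ with $Q$ acyclic.
\begin{itemize}
\item[a.] If $\alpha$ is a Schur root, then every module in $\cM(\alpha)$ is a brick. If $\alpha$ is real, then $M(\alpha)$ is the exceptional module of dimension $\alpha$.
\item[b.] Let $\beta=\alpha_1+\dots+\alpha_s$ be the canonical decomposition. Choose $M_i\in\cM(\alpha_i)$ so that $M_i\not\cong M_j$ whenever $i\ne j$ and $\alpha_i=\alpha_j$ is imaginary. Then
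\[
\Ext^1(M_i,M_j)=0\qquad\text{for all } i\neq j .
\]
The orbits of the modules $M_1\oplus\dots\oplus M_s$ obtained in this way form a dense subset of $\Rep_A(\beta)$.
\end{itemize}
\end{corollary}
\begin{proof}
Part (a) follows from (ii) and corollaries \ref{cor:grass} and \ref{cor:open}.

For (b), let $i\ne j$. Suppose first that $\alpha_i$ is real. By corollary \ref{cor:open} with $E=M_i$, the Hom spaces between $M_i$ and $M_j$ have their general dimensions. So do the extension groups, and they vanish by (i).

Suppose next that both roots are imaginary, and let $N_i,N_j$ be a general pair. A nonzero map $N_i\to N_j$ would be injective or surjective by (i) and (iii). Since $A$ is hereditary, the zero space $\Ext^1(N_j,N_i)$ would then map onto $\Ext^1(N_i,N_i)$ or onto $\Ext^1(N_j,N_j)$, which is impossible. Hence $\Hom$ and $\Ext^1$ between $N_i$ and $N_j$ vanish in both directions, and $\langle\alpha_i,\alpha_j\rangle=\langle\alpha_j,\alpha_i\rangle=0$.

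For a submodule $U\subset N_i$ we now have $\Hom(N_j,U)=0$ and $\Ext^1(U,N_j)=0$. Therefore $\theta_{\alpha_j}(\dv U)\le0$. By (ii), $N_i$ is stable for $\theta=\theta_{\alpha_i}+\theta_{\alpha_j}$, and by symmetry so is $N_j$. Corollary \ref{cor:grass} shows that $M_i$ and $M_j$ are $\theta$-stable too. They are not isomorphic, so $\Hom(M_i,M_j)=0$. As the Euler form vanishes, $\Ext^1(M_i,M_j)=0$.

Finally, two general representations of the same imaginary dimension are not isomorphic, since there is no open orbit. By proposition \ref{prop:family}, the allowed tuples $(M_i)$ are dense in $\prod_i\Rep_A(\alpha_i)$. The last assertion follows from the definition of the canonical decomposition.
\end{proof}

\begin{corollary}\label{cor:expander}
Let $n,d\ge1$, and let $\ell\ge\max(n,d)$ be prime. Define operators on $\kk[z]_{<d}$ by
\[
(B_jf)(z)=(z-j)^{d-1}f\Bigl(j+\frac{\ell}{z-j}\Bigr),\qquad j=1,\dots,n .
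\]
For every $m\leq d$, the number
\[
m'=\min_{\dim U=m}\dim(B_1U+\dots+B_nU)
\]
is as large as it is for any $n$-tuple of $d\times d$ matrices. It satisfies
\[
n\,m(d-m')\le m(d-m)+m'(d-m').
\]
\end{corollary}
\begin{proof}
These operators form $M((d,d))$ for the quiver with $n$ parallel arrows, with both ends of the $j$-th arrow placed at $j$. This module has a submodule of dimension $\gamma=(m,m')$. By corollary \ref{cor:grass}, a general representation has one too, and hence every representation does, because the condition is closed. The inequality says that $\langle\gamma,(d,d)-\gamma\rangle\ge0$.
\end{proof}

For instance, when $n=3$ every subspace of dimension at most $d/2$ is expanded by a factor of at least $(5-\sqrt5)/2$. This is the optimal constant found in \cite{Rei}.

\subsection{Reduction of the stabilizer}\label{sec:proof}
The powers of $\ell$ in \eqref{eq:module} are chosen so that, modulo $\ell$, the stabilizer of the module contains the unipotent groups of all the osculating flags.

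\begin{lemma}\label{lem:lift}
Let $M\in\cM(\beta,r)$, let $\pi$ be a port, and let $0\le i<j<\beta_{x(\pi)}$. There is a homomorphism $u:\mathbb G_a\to\G$ over $\Z_{(\ell)}$ whose generic fiber fixes $M$, and whose reduction modulo $\ell$ is the root subgroup $e_i^\pi\mapsto e_i^\pi+s\,e_j^\pi$ in the factor $\GL(V_\pi)$.
\end{lemma}
\begin{proof}
Conjugating by an element congruent to $1$ does not change the reduction, so we may assume that $M=M(\beta,r)$. Let $\partial=\sum_aM_a$, acting on $\bigoplus_\rho V_\rho$, with $M_a$ going from $V_{a^-}$ to $V_{a^+}$. An element of $\G$ fixes $M$ exactly when it commutes with $\partial$. Write $\varepsilon^\rho(i,j)$ for the matrix unit that sends $e_i^\rho$ to $e_j^\rho$. It suffices to find an integral $\nu\in\bigoplus_\rho\End(V_\rho)$ such that
\[
\nu\partial=\partial\nu,\qquad\nu^2=0,\qquad \nu\equiv\varepsilon^\pi(i,j)\pmod\ell ,
\]
for then we can take $u(s)=1+s\nu$.

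Put $d=\beta_{x(\pi)}$. Let $a$ and $b$ be the arrows with $a^+=\pi=b^-$; a missing arrow is given rank zero. There are three cases, which are disjoint because $r(b)\le d-r(a)$.
\begin{itemize}
\item[Case 1:] $j\ge r(b)$ and $i<d-r(a)$. Then $\partial e^\pi_j=0$, and $e_i^\pi$ does not occur in the image of $\partial$. So $\nu=\varepsilon^\pi(i,j)$ satisfies $\partial\nu=0=\nu\partial$.
\item[Case 2:] $j<r(b)$. Put $d'=\beta_{hb}$ and
\[
\nu=\varepsilon^\pi(i,j)+\ell^{\,j-i}\,\varepsilon^{b^+}(d'-1-i,\ d'-1-j).
\]
Both $\partial\nu$ and $\nu\partial$ send $e_i^\pi$ to $\ell^{\,j}e^{b^+}_{d'-1-j}$ and kill all other basis vectors.
\item[Case 3:] $i\ge d-r(a)$. Put
\[
\nu=\varepsilon^\pi(i,j)+\ell^{\,j-i}\,\varepsilon^{a^-}(d-1-i,\ d-1-j).
\]
Both $\partial\nu$ and $\nu\partial$ send $e^{a^-}_{d-1-i}$ to $\ell^{\,d-1-i}e_j^\pi$ and kill all other basis vectors.
\end{itemize}
In cases 2 and 3, one matrix unit involves two basis vectors outside $\ker\partial$, and the other involves two basis vectors inside it. So the four vectors are distinct even when the two ports coincide, and $\nu^2=0$. The congruence holds because $j>i$.
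\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
The reduced variety $Y$ is defined over a finitely generated subfield $K\subset\kk$. Extend the $\ell$-adic valuation of $\mathbb Q$ to a discrete valuation of $K$, first by Gauss valuations along a transcendence basis and then across a finite extension. Let $R$ be its valuation ring, and let $\kappa$ be an algebraic closure of the residue field. The lattices $R[z]_{<\beta_x}$ give projective models $X_R\subset\widetilde X_R$.

Let $\cY$ be the closure of $Y_K$ in $\widetilde X_R$. It is flat over $R$, so $\dim\cY_\kappa=\dim Y$. Let $u$ be one of the homomorphisms of lemma \ref{lem:lift}. Its generic fiber lies in $H$, and so preserves $Y$. The scheme $\mathbb G_a\times\cY$ is flat over $R$, so it is the closure of its generic fiber. Hence $u$ preserves $\cY$.

It follows that $\cY_\kappa$ is stable under $\prod_\pi N_{p(\pi)}$. As a set it is therefore a finite union of products $\Omega=\prod_\pi\Omega_\pi$, where $\Omega_\pi$ is a Schubert cell at the reduction of $p(\pi)$, and $\dim\Omega\le\dim Y$. For each such product,
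\[
X_\kappa\cap\Omega=\prod_{x}\ \bigcap_{x(\pi)=x}\Omega_\pi .
\]
The ports at a vertex have distinct reductions, and $\ell\ge\beta_x$. So lemma \ref{lem:wronski} applies at each vertex and gives
\[
\dim(X_\kappa\cap\Omega)\le\dim X-\codim\Omega=\dim\Omega-c\le\dim Y-c .
\]
The scheme $X_R\cap\cY$ is projective over $R$. The dimension of its generic fiber is thus at most that of its special fiber, and the generic fiber is empty if the special fiber is. This proves the theorem.
\end{proof}

\section{Homomorphisms from Arbitrary Modules}\label{sec:hom}

Corollary \ref{cor:open} compares $M$ with modules that have open orbits. We now allow any test module $T$. In this section $A=\kk Q$. Put
\[
f_T(\beta)=\max_{I}\,\langle\dv I,\beta\rangle,\qquad
C(\xi)=\sum_x\xi_x^2+\sum_a\xi_{ta}\xi_{ha},
\]
where $I$ runs over the quotients of $T$, including zero. Crawley-Boevey \cite{CB1} showed that $f_T(\beta)$ is the limit of $\frac1d\dim\Hom(T,N)$ for general $N$ of dimension $d\beta$. The osculating module attains this value with an error independent of $\beta$.

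\begin{proposition}\label{prop:approx}
Suppose that $\dv T\le\xi$. Every representation $N$ of dimension $\beta$ satisfies $\dim\Hom(T,N)\ge f_T(\beta)$, and every $M\in\cM(\beta)$ satisfies
\[
\dim\Hom(T,M)\le f_T(\beta)+C(\xi).
\]
\end{proposition}
\begin{proof}
For a quotient $I$ of $T$ we have
\[
\dim\Hom(T,N)\ge\dim\Hom(I,N)\ge\langle\dv I,\beta\rangle .
\]
For the upper bound, let $\gamma\le\xi$ be the rank vector of a general map $T\to M$. Taking images maps a dense open subset of $\Hom(T,M)$ to $\Gr_\gamma(M)$, with fibers of dimension at most $\sum_x\xi_x\gamma_x$. By corollary \ref{cor:grass},
\[
\dim\Hom(T,M)\le\langle\gamma,\beta\rangle-\langle\gamma,\gamma\rangle+\sum_x\xi_x\gamma_x\le f_T(\beta)+C(\xi).\qedhere
\]
\end{proof}

Two parameters suffice to remove the error. The idea is the regularity lemma of \cite{IQS}. Fix $d\geq 1$ and a primitive $d$-th root of unity $\zeta$. Let $D=\operatorname{diag}(1,\zeta,\dots,\zeta^{d-1})$, and let $S$ be the cyclic shift matrix, so that $DS=\zeta SD$. The products $D^iS^j$ with $0\le i,j<d$ form a basis of the $d\times d$ matrices.

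Write the maps of $M(d\beta)$ in the monomial bases, and cut them into $d\times d$ blocks. Let $M_d(u,v)$ be the representation obtained by replacing each block
\[
\sum_{i,j}c_{ij}D^iS^j\qquad\text{by}\qquad\sum_{i,j}c_{ij}\,u^iv^jD^iS^j .
\]
Thus $M_d(1,1)=M(d\beta)$.

\begin{theorem}\label{thm:hitting}
Let $d>C(\xi)$ and $L=d^2\sum_x\xi_x\beta_x$. For every representation $T$ with $\dv T\le\xi$, there are $u,v\in\{0,1,\dots,L\}$ such that
\[
\dim\Hom(T,M_d(u,v))=d\,f_T(\beta).
\]
This is the least value of $\dim\Hom(T,N)$ among all $N$ of dimension $d\beta$.
\end{theorem}
\begin{proof}
The space $\Hom(T,N)$ is the kernel of
\[
\delta^T_N:\bigoplus_x\Hom(T_x,N_x)\longrightarrow\bigoplus_a\Hom(T_{ta},N_{ha}),\qquad
(f_x)\mapsto(N_af_{ta}-f_{ha}T_a).
\]
Take $N=M_d(u,v)$ with $u,v$ indeterminates. Then $\delta^T_N$ is a matrix of $d\times d$ blocks, each lying in the $\kk$-algebra $\Lambda$ generated by $uD$ and $vS$.

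The monomials $(uD)^i(vS)^j$, for $i,j\ge0$, are linearly independent over $\kk$. So $\Lambda$ is a skew polynomial ring, and in particular a domain. It is finite over the central subring $\kk[u^d,v^d]$. Inverting the nonzero elements of this subring gives a finite-dimensional domain over a field, hence a division ring, contained in the $d\times d$ matrices over $\kk(u,v)$. Gaussian elimination over this division ring shows that the rank of $\delta^T_N$ is a multiple of $d$. The number of columns is a multiple of $d$, and hence so is the nullity.

This nullity is at most the nullity at $u=v=1$. By proposition \ref{prop:approx}, it therefore lies between $df_T(\beta)$ and $df_T(\beta)+C(\xi)$. As $d>C(\xi)$, it equals $df_T(\beta)$.

Choose a nonzero minor of the largest possible size. Its size is at most $d\sum_x\xi_x\beta_x$, and the entries have degree less than $d$ in each variable. So the minor has degree at most $L$ in each variable, and is nonzero at some point of $\{0,\dots,L\}^2$. The last assertion is the lower bound of proposition \ref{prop:approx}.
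\end{proof}

If $\langle\xi,\beta\rangle=0$, then a representation $T$ of dimension $\xi$ is semistable for the weight $-\langle-,\beta\rangle$ exactly when $f_T(\beta)=0$. The unstable locus is therefore the common zero set of the $(L+1)^2$ semi-invariants $T\mapsto\det\delta^T_{M_d(u,v)}$.

The \emph{noncommutative rank} of a tuple $(A_1,\dots,A_n)$ of $s\times s$ matrices is the supremum of $\frac1d\rank\sum_jA_j\otimes B_j$, taken over all $d$ and all $d\times d$ matrices $B_j$.

\begin{corollary}\label{cor:nc}
Given $n$ and $s$, put $d=s^2(2n^2+1)+1$. One can construct, deterministically and in time polynomial in $n$ and $s$, a list of $n$-tuples of rational $d\times d$ matrices with the following property. For every $n$-tuple $(A_j)$ of $s\times s$ matrices over $\kk$, some tuple $(B_j)$ on the list makes $\frac1d\rank\sum_jA_j\otimes B_j$ equal to the noncommutative rank of $(A_j)$.
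\end{corollary}
\begin{proof}
Let $Q$ have $n$ arrows $a_1,\dots,a_n$ from a vertex $1$ to a vertex $2$, and let $\beta=(1,1)$. Let $T$ be the representation with generators $y_1,\dots,y_s$ at vertex $1$ and relations
\[
\sum_{j,m}(A_j)_{im}\,a_jy_m=0,\qquad i=1,\dots,s .
\]
For $N=(B_1,\dots,B_n)$ we have $\Hom(T,N)=\ker\sum_jA_j\otimes B_j$. Also $\dv T\le\xi=(s,ns)$, and $C(\xi)=d-1$. By proposition \ref{prop:approx} and theorem \ref{thm:hitting}, the noncommutative rank is $s-f_T(\beta)$, and it is attained at one of the representations $M_d(u,v)$.

It remains to make the entries rational. Take the placement of corollary \ref{cor:expander}, with $\ell\le2d$. The entries of $M(d\beta)$ are then integers of polynomial bit length. The coefficients $c_{ij}$ are given by a discrete Fourier transform. So each entry of $M_d(u,v)$ is an explicit polynomial in $u,v,\zeta$ with rational coefficients and of degree less than $d$ in each, once exponents of $\zeta$ are reduced modulo $d$. Replace $\zeta$ by a third variable $w$. The minor used in the proof of theorem \ref{thm:hitting} becomes a nonzero polynomial of degree at most $L$ in each of $u,v,w$. The $(L+1)^3$ tuples with $u,v,w\in\{0,\dots,L\}$ form the required list.
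\end{proof}

\subsection{Example}\label{sec:example}
We close with two small cases. First let $Q$ have three parallel arrows, and let $\beta=(3,3)$ and $\ell=3$. Place both ends of the arrows at $0$, $\infty$ and $1$, respectively. In the basis $1,z,z^2$, the module $M(\beta)$ is given by
\[
\begin{bmatrix}0&0&9\\0&3&0\\1&0&0\end{bmatrix},\qquad
\begin{bmatrix}0&0&1\\0&3&0\\9&0&0\end{bmatrix},\qquad
\begin{bmatrix}1&-2&4\\-2&1&4\\1&1&1\end{bmatrix}.
\]
The first two matrices form an up-and-down module for the Kronecker quiver, a sum of three band modules. The third is not monomial in this basis, and it makes the module a brick, by corollary \ref{cor:kac}. Since $\langle(1,2),(2,1)\rangle=1$, corollary \ref{cor:grass} shows that the submodules of dimension $(1,2)$ form a curve, as they do for a general representation.

Next let $Q$ be the four subspace quiver, with $\beta=(1,1,2,2;3)$ and $\ell=3$. Place the four heads at $0,\infty,1,-1$. Then $M(\beta)$ consists of the lines $\kk z^2$ and $\kk 1$ and the planes $\{f(1)=0\}$ and $\{f(-1)=0\}$ in $\kk[z]_{<3}$. In a general representation, the sum of the lines is complementary to the intersection of the planes, and the canonical decomposition is
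\[
(1,1,1,1;2)+(0,0,1,1;1).
\]
In $M(\beta)$ the intersection is spanned by $z^2-1$, which lies in the sum of the lines. So $M(\beta)$ does not split in this way, although all its quiver Grassmannians have the general dimension. This is why corollary \ref{cor:kac} applies the formula to each term of the canonical decomposition separately.

\end{document}
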